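\documentclass[11pt, letterpaper]{amsart}
\usepackage{amssymb, hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}

\begin{document}

\title[The small ball constant of the planar Brownian sheet]{The small ball constant of the planar Brownian sheet and applications to laws of the iterated logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The probability that the two-parameter Brownian sheet stays within $\eps$ of zero on the unit square is shown to equal $\exp(-\kappa \eps^{-2}(L^3 + 3L^2\log L + O(L^2)))$, where $L = \log(1/\eps)$ and $\kappa$ is an absolute constant. This sharpens Talagrand's theorem, which gives the order of magnitude of the exponent. The constant is identified as the growth rate of the principal Dirichlet eigenvalues of an explicit sequence of polytopes, whose cube roots turn out to be additive up to a bounded error; it lies strictly between $10^{-3}$ and $2/\pi^2$. A small ball constant is also shown to exist for the planar fractional Brownian sheet of any Hurst index. Exact asymptotics for weighted uniform norms follow, as does the constant in Chung's law of the iterated logarithm for the sheet and for the sequential Kolmogorov-Smirnov statistic.
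\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Discussion}

The small ball problem for a continuous Gaussian field $X$ on a compact set asks for the behaviour of
\[
\phi_X(\eps) := -\log \bP[\norm{X}_\infty \le \eps], \qquad \eps \downarrow 0.
\]
It has two stages. The first is to find the order of magnitude of $\phi_X$. The second is to show that $\phi_X$, divided by that order, converges; the limit is called the \emph{small ball constant}, and it is this number that enters limit theorems. For Brownian motion on $[0,1]$, the order is $\eps^{-2}$ and the constant is $\pi^2/8$, which leads to Chung's law of the iterated logarithm \cite{Chu48}. Closed forms are rare, but for many one-parameter processes existence of the constant follows from subadditivity in time: see \cite{dA83} for vector-valued Brownian motion, \cite{LL98} for fractional Brownian motion, \cite{LS05} for fractional stable processes, and \cite{LS01} for a survey.

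The basic multiparameter example is the Brownian sheet $B$ on $[0,1]^2$, the centred Gaussian field with covariance $(t \wedge t')(u \wedge u')$. For the $L^2$ norm, both stages were carried out in \cite{Csa84}. For the uniform norm, the first stage was completed in 1994: there exist $0 < c_1 \le c_2 < \infty$ such that, for small $\eps$,
\begin{equation} \label{eq:talagrand}
c_1 \eps^{-2} \log^3(1/\eps) \le \phi_B(\eps) \le c_2 \eps^{-2} \log^3(1/\eps).
\end{equation}
The upper bound is from \cite{LT86} and \cite{Bas88}. The lower bound is Talagrand's theorem \cite{Tal94}; see \cite{Tem95} for an approach via Riesz products. The order for planar fractional sheets is found in \cite{BL02}, and the order $\eps^{-2}\log^{2d-1}(1/\eps)$ for sheets with $d \ge 3$ parameters was obtained very recently in \cite{BNU26} and \cite{Wen26}. All these uniform estimates hold up to multiplicative constants. To the best of our knowledge, it has remained open whether $c_1$ and $c_2$ in \eqref{eq:talagrand} can be taken arbitrarily close, that is, whether the planar sheet has a small ball constant.

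The logarithm in \eqref{eq:talagrand} is what defeats the one-parameter method. Cutting the square into $m^2$ congruent pieces compares $\eps^2\phi_B(\eps)$ with $(m\eps)^2\phi_B(m\eps)$, and shows that this quantity is essentially monotone. That would settle the matter if the quantity were bounded, but says nothing about how regularly it diverges. What is needed instead is a comparison of two radii $\eps_1$ and $\eps_2$ with their \emph{product}.

\subsection*{Contribution}

We show that the constant exists, and find the next term as well: with $L = \log(1/\eps)$,
\begin{equation} \label{eq:intro_main}
\phi_B(\eps) = \kappa\, \eps^{-2} \left( L^3 + 3 L^2 \log L + O(L^2) \right), \qquad \eps \downarrow 0.
\end{equation}
The same expansion, with the same $\kappa$, holds for the pinned sheet, the Kiefer process and the Brownian pillow.

The argument treats the first parameter as time. The field then becomes a family of continuous martingales indexed by the second parameter, and its restriction to a dyadic grid of mesh $2^{-k}$ is a standard Brownian motion in a finite-dimensional reproducing kernel Hilbert space. The cost of confining this motion to the uniform unit ball is a principal Dirichlet eigenvalue $\lambda_k$. The steps are the following.

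\begin{enumerate}
\item Section \ref{sec:eigen} establishes that
\[
\lambda_j^{1/3} + \lambda_k^{1/3} - 7 \le \lambda_{j+k}^{1/3} \le \lambda_j^{1/3} + \lambda_k^{1/3}, \qquad j, k \in \bN.
\]
The left inequality is the substantial one: coarse and fine scales gain only a bounded amount by cooperating. It follows that $\kappa := (2/\log 2)^3 \lim_{k} \lambda_k / k^3$ exists, with an explicit rate of convergence. We also prove that $10^{-3} < \kappa < 2/\pi^2$. The two facts on ground state energies that are used here are recorded in Appendix \ref{sec:energy}.
\item In Section \ref{sec:small}, $\phi_B(\eps)$ is compared with $\lambda_k/\eps^2$ at the resolution $2^k \approx L^2/\eps^2$. This gives \eqref{eq:intro_main}, which is Theorem \ref{thm:main}.
\item Fractional sheets have no martingale structure, but the subadditive half of the argument can be recovered from the Gaussian correlation inequality. This yields a small ball constant for every Hurst index in Theorem \ref{thm:fractional}.
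\end{enumerate}

We do not obtain a closed form for $\kappa$. The value $2/\pi^2$ is the one produced by a log-correlated Gaussian trial state, so the strict inequality above rules out the most natural candidate.

\subsection*{Applications to weighted norms and laws of the iterated logarithm}

In Section \ref{sec:app} we show that, for a Riemann integrable weight $w$, the small ball constant of $wB$ is $\kappa \int w^2$. This is a planar analogue of the formula in \cite{Mog74}. We then identify the constant in Chung's law as $\sqrt{\kappa/8}$, both for the sheet and for the running maximum of the Kolmogorov-Smirnov statistic. The estimate \eqref{eq:talagrand} only shows that these lower limits are positive and finite.

\subsection*{Notation}

We write $\bN = \{1, 2, \ldots\}$. Logarithms are natural, $L$ always stands for $\log(1/\eps)$, and $\norm{\cdot}_\infty$ is the supremum norm on $[0,1]$ or $[0,1]^2$.

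Let $V$ be a finite-dimensional Euclidean space. A \emph{test function} is a compactly supported Lipschitz function $\psi : V \to \bR$. For continuous $U : V \to \bR$ that tends to infinity at infinity, set
\[
Q_U(\psi) := \int_V \Big( \frac12 |\nabla \psi|^2 + U \psi^2 \Big), \qquad \cE(U) := \inf \Big\{ Q_U(\psi) \ \Big| \ \int_V \psi^2 = 1 \Big\}.
\]
The infimum runs over test functions or, equivalently, over $W^{1,2}(V)$. For a bounded open convex $D \subset V$, we denote by $\lambda(D)$ the infimum of $\frac12\int |\nabla\psi|^2$ over normalised test functions vanishing outside $D$. This is the principal Dirichlet eigenvalue of $-\frac12\Delta$ on $D$, and $\lambda(rD) = \lambda(D)/r^2$.

\emph{Anderson's inequality} \cite{And55} states that, for a centred Gaussian element $X$ of a separable Banach space, a symmetric convex Borel set $S$ and a vector $x$, the function $s \mapsto \bP[X + sx \in S]$ is nonincreasing on $[0,\infty)$. In particular, $\bP[X + Y \in S] \le \bP[X \in S]$ whenever $Y$ is independent of $X$.

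\section{Principal Eigenvalues of Dyadic Uniform Balls} \label{sec:eigen}

\subsection{Spaces of dyadic bridges} \label{subsec:spaces}

Let $\cH$ be the space of absolutely continuous $f : [0,1] \to \bR$ with $f(0) = f(1) = 0$ and $\norm{f}_\cH^2 := \int_0^1 |f'|^2 < \infty$. Its reproducing kernel is $c(u,v) := u \wedge v - uv$. Since $c(u,u) \le 1/4$,
\begin{equation} \label{eq:lip}
\norm{f}_\infty \le \tfrac12 \norm{f}_\cH, \qquad f \in \cH.
\end{equation}
For $k \in \bN$, let $V_k \subset \cH$ be the span of the functions $c(\cdot, i2^{-k})$, $0 < i < 2^k$. It consists of the elements of $\cH$ that are affine on each dyadic interval of length $2^{-k}$. Gradients and volumes on $V_k$ refer to the inner product of $\cH$, and we write $\cE_k$ for the functional $\cE$ on $V_k$.

\begin{definition}
For $k \in \bN$, the \textbf{dyadic uniform ball} is $D_k := \{ f \in V_k \mid \norm{f}_\infty < 1\}$. We set
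\begin{equation} \label{eq:h}
\lambda_k := \lambda(D_k), \qquad h_k := \min_{r > 0} \Big( \frac{\lambda_k}{r^2} + r \Big) = \Big( \frac{27}{4} \lambda_k \Big)^{1/3}.
\end{equation}
\end{definition}

Fix $j, k \in \bN$, and let $m = 2^j$. Every $f \in V_{j+k}$ can be written uniquely as
\begin{equation} \label{eq:split}
f = g + \beta, \qquad \beta(u) = \sum_{i=1}^m b_i(mu - i + 1),
\end{equation}
with $g \in V_j$ and $b_1, \ldots, b_m \in V_k$, the latter being extended by zero outside $[0,1]$. On each cell $[(i-1)/m, i/m]$, the derivative $g'$ is constant and $\beta'$ has mean zero. Hence $\norm{f}_\cH^2 = \norm{g}_\cH^2 + m \sum_i \norm{b_i}_\cH^2$, and in these coordinates
\begin{equation} \label{eq:grad}
|\nabla \psi|^2 = |\nabla_g \psi|^2 + \frac1m \sum_{i=1}^m |\nabla_{b_i} \psi|^2.
\end{equation}
The fine components enter \eqref{eq:grad} through an \emph{average}, whereas they enter the uniform norm through a maximum. Our task is to reconcile the two.

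\subsection{From constraints to potentials}

For continuous $f : [0,1] \to \bR$, let $\rho_0(f) := \norm{f}_\infty$, let
\[
\rho_1(f) := \tfrac12 \big( \max f + \max(-f) \big)
\]
be the uniform distance of $f$ from the constants, and let $\rho_2(f)$ be its uniform distance from the affine functions. All three are norms on $V_k$, and $\rho_2 \le \rho_1 \le \rho_0$. We shall twice use the cut-off function
\[
\theta(s) := \sqrt2 \cos(\pi s) 1_{\{|s| \le 1/2\}}, \qquad \int \theta^2 = 1, \quad \int \theta\theta' = 0, \quad \int |\theta'|^2 = \pi^2.
\]

\begin{lemma} \label{lem:soft}
For every $k \in \bN$, we have $h_k - 13/4 \le \cE_k(\rho_2) \le \cE_k(\rho_1) \le \cE_k(\rho_0) \le h_k$.
\end{lemma}

\begin{proof}
The two middle inequalities are clear. The last one follows by using test functions that vanish outside $rD_k$.

For $y \in \bR$, set $\chi_y(f) := \theta(\norm{f}_\infty - y)$. By \eqref{eq:lip}, $\frac12 \int |\nabla\chi_y|^2 \ud y \le \pi^2/8$. If $\chi_y$ is not identically zero, then $r := y + 1/2$ is positive, and $\chi_y$ vanishes unless $r - 1 < \norm{f}_\infty < r$. Therefore, for every test function $\psi$,
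\[
Q_{\rho_0}(\chi_y\psi) \ge \Big( \frac{\lambda_k}{r^2} + r - 1 \Big) \int \chi_y^2\psi^2 \ge (h_k - 1) \int \chi_y^2 \psi^2 .
\]
Lemma \ref{lem:localise} gives $\cE_k(\rho_0) \ge h_k - 1 - \pi^2/8$.

Next, identify the affine functions $\ell$ on $[0,1]$ with $\bR^2$. For $f \in V_k$, let $p_f$ be the probability density on $\bR^2$ proportional to $e^{-F(\ell)}$, where $F(\ell) := 3\norm{f - \ell}_\infty$, and set $\chi_\ell(f) := p_f(\ell)^{1/2}$. The vector $\nabla_f \log p_f(\ell)$ equals $-\nabla_f F(\ell)$ minus its mean under $p_f$, and $|\nabla_f F| \le 3/2$ by \eqref{eq:lip}. Thus
\[
\frac12 \int |\nabla \chi_\ell|^2 \ud\ell = \frac18 \int |\nabla_f \log p_f(\ell)|^2 p_f(\ell) \ud\ell \le \frac{9}{32}.
\]
If $\ell_0$ minimises the convex function $F$, then $F(\ell) - F(\ell_0) \le \langle \nabla_\ell F(\ell), \ell - \ell_0 \rangle$. Integration by parts shows that the right-hand side has mean $2$ under $p_f$. Consequently,
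\[
\rho_2(f) \ge \int \chi_\ell(f)^2 \big( \norm{f - \ell}_\infty - 2/3 \big) \ud\ell .
\]
The function $\ell \mapsto \cE_k(\norm{\cdot - \ell}_\infty)$ is even, and it is convex by Lemma \ref{lem:convex}; so it is at least $\cE_k(\rho_0)$. Lemma \ref{lem:localise} now gives $\cE_k(\rho_2) \ge \cE_k(\rho_0) - 2/3 - 9/32$. Finally, $1 + \pi^2/8 + 2/3 + 9/32 < 13/4$.
\end{proof}

\subsection{Approximate additivity}

The next result is the key estimate. Whatever the fine component may be, the coarse component must pay its own full energy in addition to the average size of the fine one.

\begin{lemma} \label{lem:frozen}
In the notation of \eqref{eq:split}, for any fixed $b_1, \ldots, b_m \in V_k$,
\[
\cE_j\big( \rho_1(\cdot + \beta) \big) \ge \cE_j(\rho_1) + \frac1m \sum_{i=1}^m \rho_2(b_i) - 6.
\]
\end{lemma}

\begin{proof}
\noindent\underline{Step 1}: For $p, q \in \bR^m$, define the potential
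\[
U_{p,q}(g) := \frac12 \max_{1 \le i \le m} \big( p_i + g(i/m) \big) + \frac12 \max_{1 \le i \le m} \big( q_i - g(i/m) \big), \qquad g \in V_j .
\]
It is jointly convex in $(p,q,g)$, so $(p,q) \mapsto \cE_j(U_{p,q})$ is convex by Lemma \ref{lem:convex}. Regard the elements of $V_j$ as $1$-periodic functions. The map $g \mapsto g(\cdot + 1/m) - g(1/m)$ is a linear isometry of $V_j$, and the expression defining $U_{p,q}$ does not change when a constant is added to $g$. Hence $\cE_j(U_{p,q})$ is invariant under simultaneous cyclic shifts of $p$ and $q$. Averaging over these shifts replaces $p$ and $q$ by constant vectors, and convexity yields
\begin{equation} \label{eq:average}
\cE_j(U_{p,q}) \ge \cE_j(\rho_1) + \frac1m \sum_{i=1}^m \frac{p_i + q_i}{2}.
\end{equation}

\smallskip
\noindent\underline{Step 2}: We reduce to \eqref{eq:average} by localising all increments of $g$ at once. Set $\delta_i(g) := g(i/m) - g((i-1)/m)$, and
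\[
\chi_y(g) := \prod_{i=1}^m \theta\big( \delta_i(g) - y_i \big), \qquad y \in \bR^m .
\]
Each linear functional $\delta_i$ has norm at most $m^{-1/2}$. Mixed terms vanish upon integration in $y$, so $\frac12 \int |\nabla\chi_y|^2 \ud y = \frac12\pi^2 \sum_i |\nabla\delta_i|^2 \le \pi^2/2$. This cost does not depend on $m$.

Fix $y$ such that $\chi_y(g_0) \ne 0$ for some $g_0 \in V_j$. Let $p_i$ and $q_i$ be the maxima over the $i$th cell of $g_0 + \beta$ and $-(g_0 + \beta)$, respectively. Since $g_0$ is affine on that cell,
\begin{equation} \label{eq:cell}
(p_i + q_i)/2 \ge \rho_2(b_i).
\end{equation}
If $\chi_y(g) \ne 0$, then $|\delta_i(g - g_0)| \le 1$ for all $i$. On the $i$th cell, $g - g_0$ then differs by at most $1$ from its value at $i/m$, and it follows that
\[
\rho_1(g + \beta) \ge U_{p,q}(g - g_0) - 1 .
\]
Combining this with \eqref{eq:average}, \eqref{eq:cell} and the translation invariance of $\cE_j$, we obtain
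\[
Q_{\rho_1(\cdot + \beta)}(\chi_y\psi) \ge \Big( \cE_j(\rho_1) + \frac1m \sum_{i=1}^m \rho_2(b_i) - 1 \Big) \int \chi_y^2\psi^2
\]
for every test function $\psi$. The claim follows from Lemma \ref{lem:localise}, because $1 + \pi^2/2 < 6$.
\end{proof}

\begin{theorem} \label{thm:additive}
For all $j, k \in \bN$,
\begin{equation} \label{eq:additive}
h_j + h_k - 13 \le h_{j+k} \le h_j + h_k .
\end{equation}
Consequently, $\alpha := \lim_{k \to \infty} h_k/k$ exists in $[0,\infty)$, and the constant
\begin{equation} \label{eq:kappa}
\kappa := \frac{32}{27} \Big( \frac{\alpha}{\log 2} \Big)^3 = \Big( \frac{2}{\log 2} \Big)^3 \lim_{k \to \infty} \frac{\lambda_k}{k^3}
\end{equation}
satisfies
\begin{equation} \label{eq:rate}
0 \le \lambda_k^{1/3} - \kappa^{1/3} \log\big( 2^{k/2} \big) \le 7, \qquad k \in \bN .
\end{equation}
\end{theorem}

\begin{proof}
In \eqref{eq:split}, if $g \in rD_j$ and all $b_i \in sD_k$, then $f \in (r+s)D_{j+k}$. Product test functions and \eqref{eq:grad} give
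\[
\frac{\lambda_{j+k}}{(r+s)^2} \le \frac{\lambda_j}{r^2} + \frac{\lambda_k}{s^2}.
\]
Adding $r + s$ and minimising proves the right inequality in \eqref{eq:additive}.

Let $\psi$ be a normalised test function on $V_{j+k}$. Use \eqref{eq:grad}, and apply Lemma \ref{lem:frozen} to the integral in $g$, with $b_1, \ldots, b_m$ held fixed:
\[
Q_{\rho_1}(\psi) \ge \cE_j(\rho_1) - 6 + \frac1m \sum_{i=1}^m \int \Big( \frac12 |\nabla_{b_i}\psi|^2 + \rho_2(b_i)\psi^2 \Big).
\]
Each of the $m$ integrals is at least $\cE_k(\rho_2)$, as one sees by integrating first in $b_i$. By Lemma \ref{lem:soft},
\[
h_{j+k} \ge \cE_{j+k}(\rho_1) \ge \cE_j(\rho_1) + \cE_k(\rho_2) - 6 \ge h_j + h_k - 13 .
\]

Thus $(h_k)$ is subadditive and $(h_k - 13)$ is superadditive. Fekete's lemma gives the existence of $\alpha$, together with $\alpha k \le h_k \le \alpha k + 13$. Multiplying by $(4/27)^{1/3} < 7/13$ yields \eqref{eq:rate}.
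\end{proof}

\begin{remark}
By \eqref{eq:rate}, the single eigenvalue $\lambda_k$ determines $\kappa^{1/3}$ up to an error of at most $21/k$.
\end{remark}

\subsection{Bounds on the constant}

Positivity of $\kappa$ could be deduced from \eqref{eq:talagrand}, but we prefer a direct proof with a numerical value. It telescopes maxima over dyadic intervals, a device used in \cite{DH91} for branching random walks and in \cite{BDL26} for private counting. The upper bound uses the square root of the summation matrix, as in \cite{FHU23}.

\begin{proposition} \label{prop:bounds}
It holds that $10^{-3} < \kappa < 2/\pi^2$.
\end{proposition}

\begin{proof}
\noindent\underline{Step 1}: \emph{The lower bound.} For a dyadic interval $I$, let $\Lambda_I$ be the symmetric tent of height one over $I$. The tents with $|I| > 2^{-k}$ form an orthogonal basis of $V_k$, and $\norm{\Lambda_I}_\cH^2 = 4/|I|$. In the coordinates $f = \sum_I z_I\Lambda_I$,
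\[
\frac12 |\nabla\psi|^2 = \sum_I \frac{|I|}{8} \Big( \frac{\partial\psi}{\partial z_I} \Big)^2, \qquad \sum_I |I| = k .
\]
Let $U(f) := \max f - \int_0^1 f$. Since $\rho_1(f) = (U(f) + U(-f))/2$, we have $h_k \ge \cE_k(\rho_1) \ge \cE_k(U)$.

Denote by $M_j$ the average of $\max_I f$ over the dyadic intervals $I$ of length $2^{-j}$. Then $\max f = M_0 \ge M_1 \ge \cdots \ge \int_0^1 f$. Splitting each $I$ into consecutive equal parts $I_1, \ldots, I_{16}$, we find
\[
4U(f) \ge \sum_{j=0}^{k-1} (M_j - M_{j+4}) = \sum_I |I| \Big( \max_I f - \frac1{16} \sum_{i=1}^{16} \max_{I_i} f \Big).
\]
Put $F_I := \frac1{16}\sum_i s_i \max_{I_i} f$, where $s_i = 1$ for $5 \le i \le 12$ and $s_i = -1$ otherwise. For either sign, the numbers $(1 \pm s_i)/16$ form a probability vector; so the last bracket is at least $|F_I|$.

The minima of $\Lambda_I$ on the eight middle parts add up to $11/2$, and its maxima on the other eight add up to $5/2$. Hence increasing $z_I$ by $t > 0$ increases $F_I$ by at least $3t/16$. It follows that $|F_I| \ge \frac3{16}|z_I - z_I^*|$, where $z_I^*$ depends only on the other coordinates, and
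\[
U(f) \ge \frac{3}{64} \sum_I |I|\, |z_I - z_I^*| .
\]
The lowest eigenvalue of $-\partial_z^2 + |z|$ on $\bR$ is $a_0 = 1.0187\ldots$, the modulus of the first zero of the derivative of the Airy function. Applying this in each variable $z_I$, after rescaling, gives $\cE_k(U) \ge k\, a_0 (1/8)^{1/3} (3/64)^{2/3}$. By \eqref{eq:kappa},
\[
\kappa \ge \frac{a_0^3}{3072 \log^3 2} > 10^{-3}.
\]

\smallskip
\noindent\underline{Step 2}: \emph{A family of trial states.} Let $n = 2^k$ and $r_t := 4^{-t}\binom{2t}{t}$. Recall that
\[
r_t - r_{t+1} = \frac{r_t}{2t+2} \quad (t \ge 0), \qquad \frac{1}{2\sqrt t} \le r_t \le \frac{1}{\sqrt{\pi t}} \quad (t \ge 1).
\]
Let $R$ be the $n \times n$ lower triangular matrix with entries $r_{i-j}$. Since $\sum_t r_t z^t = (1-z)^{-1/2}$, the matrix $R^2$ forms partial sums. The $i$th row of $R$ has squared length at most $2 + \pi^{-1}\log i$.

Fix a small $a > 0$, and let $\xi := (G + a\sigma)/\sqrt{1 + a^2}$, where $G$ is standard normal and $\sigma$ is an independent symmetric sign. Then
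\[
\log \bE[e^{t\xi}] = \frac{t^2}{2} - q\Big( \frac{at}{\sqrt{1+a^2}} \Big), \qquad q(s) := \frac{s^2}{2} - \log\cosh s .
\]
The function $q$ is nonnegative, increases with $|s|$, and satisfies $q(s) \sim s^4/12$ at zero. The density $p$ of $G + a\sigma$ is proportional to $e^{-y^2/2}\cosh(ay)$, so $-(\log p)''(y) \le 1 - a^2 + a^4y^2$. Therefore the Fisher information $J$ of $\xi$ satisfies
\[
J \le (1 + a^2)\big( 1 - a^2 + a^4(1 + a^2) \big) \le 1 + 3a^6 .
\]

Let $\zeta$ be a random vector in $\bR^n$ whose coordinates in the orthonormal Haar basis are independent copies of $\xi$. Its Fisher information matrix is $J$ times the identity. For $s > 0$, let $F$ be the piecewise affine function with $F(0) = 0$ and $F(i/n) = s(R\zeta)_i$. For the norm $(\int |F'|^2)^{1/2}$, orthonormal coordinates of $F$ are $\sqrt n$ times its increments, that is, $s\sqrt n\, R^{-1}\zeta$. Hence $F$ has total Fisher information
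\[
\mathcal I = \frac{J}{s^2 n} \operatorname{tr}(R^\top R) \le \frac{J}{s^2} \Big( 2 + \frac{\log n}{\pi} \Big).
\]
The orthogonal projection of $F$ on $V_k$ is $u \mapsto F(u) - uF(1)$. Its $\rho_2$-norm is at most $\norm{F}_\infty$, and passing to a marginal does not increase Fisher information. Taking for $\psi$ the square root of the density of this projection, we obtain from Lemma \ref{lem:soft}
\begin{equation} \label{eq:trial}
h_k - \frac{13}{4} \le \cE_k(\rho_2) \le \frac{\mathcal I}{8} + s\, \bE\Big[ \max_{i \le n} |(R\zeta)_i| \Big].
\end{equation}

\smallskip
\noindent\underline{Step 3}: \emph{The upper bound.} Fix $i \le n$. For each $l \in \{2, 4, 8, \ldots\}$ with $l \le i$, consider the Haar vector on the last dyadic block of length $l$ contained in $\{1, \ldots, i\}$. On this block, the $i$th row of $R$ consists of consecutive values $r_t$ with $t < 2l$; for such $t$ we have $r_t - r_{t+1} \ge r_{2l}/(4l) \ge (8\sqrt2\, l^{3/2})^{-1}$. So the corresponding Haar coefficient of the row has modulus at least
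\[
l^{-1/2} (l/2)^2 \big( 8\sqrt2\, l^{3/2} \big)^{-1} > 1/46 .
\]
There are at least $\log i - 1$ such values of $l$. Set $\gamma := \sqrt{2\pi}$ and $q_a := q\big(\gamma a/(46\sqrt{1+a^2})\big) < 1$. Then
\[
\log \bE\big[ e^{\pm\gamma (R\zeta)_i} \big] \le 2\pi + \log i - q_a(\log i - 1) \le 8 + (1 - q_a)\log n .
\]
Summing the exponential moments over $i$ and both signs, and using Jensen's inequality, the expectation in \eqref{eq:trial} is at most $v\log n + 4$, where $v := (2 - q_a)/\gamma$. Divide \eqref{eq:trial} by $\log n$ and let $k \to \infty$, to get $\alpha/\log 2 \le J/(8\pi s^2) + sv$. Minimising over $s$ gives
\[
\kappa \le \frac{Jv^2}{\pi} \le \frac{2}{\pi^2} (1 + 3a^6) \Big( 1 - \frac{q_a}{2} \Big)^2 .
\]
As $a \downarrow 0$, the ratio $q_a/a^4$ has a positive limit. The right-hand side is therefore smaller than $2/\pi^2$ for small $a$.
\end{proof}

\section{Small Ball Probabilities for Planar Sheets} \label{sec:small}

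\subsection{Boundary conditions} \label{subsec:fields}

Alongside $B$, consider the \textbf{pinned sheet} $B^\circ$, the \textbf{Kiefer process} $K$ and the \textbf{Brownian pillow} $Z$, defined on $[0,1]^2$ by
\begin{gather*}
B^\circ(t,u) := B(t,u) - tuB(1,1), \qquad K(t,u) := B(t,u) - uB(t,1), \\
Z(t,u) := K(t,u) - tK(1,u).
\end{gather*}
In the list $Z, K, B^\circ, B$, each field is the previous one plus an independent term. Anderson's inequality gives
\begin{equation} \label{eq:order}
\phi_Z \le \phi_K \le \phi_{B^\circ} \le \phi_B .
\end{equation}
The following decomposition provides a converse.

\begin{lemma} \label{lem:grid}
Divide $[0,1]^2$ into $m^2$ congruent squares, where $m \in \bN$. Then $B = Z_m + Y_m$, for independent centred Gaussian fields $Z_m$ and $Y_m$ with the following properties:
\begin{itemize}
\item the restrictions of $Z_m$ to the squares are, after affine reparametrisation, independent copies of $Z/m$;
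\item there exists $C_m < \infty$ such that $\phi_{Y_m}(\delta) \le C_m\delta^{-2}$ for $0 < \delta \le 1$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $B(t,u) = \mathsf W(1_{[0,t]} \otimes 1_{[0,u]})$, where $\mathsf W$ is white noise. Let $\Pi$ be the orthogonal projection of $L^2[0,1]$ on the functions that are constant on each of the $m$ subintervals, and let $\Pi^\perp$ be the complementary projection. Set
\[
Z_m(t,u) := \mathsf W\big( \Pi^\perp 1_{[0,t]} \otimes \Pi^\perp 1_{[0,u]} \big).
\]
The function $\Pi^\perp 1_{[0,t]}$ is supported in the subinterval containing $t$, and the first property follows by computing covariances. The remainder $Y_m$ corresponds to the projections $\Pi \otimes \Pi$, $\Pi \otimes \Pi^\perp$ and $\Pi^\perp \otimes \Pi$, so it is independent of $Z_m$.

Expanding $\Pi$ in the indicators of the subintervals exhibits $Y_m$ as a finite sum of independent terms. Each term is a bounded deterministic function multiplied either by a normal random variable or by a Brownian bridge in one of the two parameters. The small ball exponent of each term is $O(\delta^{-2})$, and independence gives the second property.
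\end{proof}

\subsection{Reduction to an eigenvalue}

The processes $K(\cdot,u)$, $u \in [0,1]$, are continuous martingales with covariations $t\,c(u,v)$. For $k \in \bN$ and $n = 2^k$, let $W(t) \in V_k$ be the piecewise affine interpolation of $K(t,\cdot)$ at the points $i/n$. For such points $u$ we have $\langle W(t), c(\cdot,u)\rangle_\cH = K(t,u)$, which shows that $W$ is a standard Brownian motion in $V_k$. The remainder $K - W$ is independent of $W$. Its restrictions to the $n$ strips $[0,1] \times [(i-1)/n, i/n]$ are, after affine reparametrisation, independent copies of $n^{-1/2}K$.

\begin{proposition} \label{prop:kiefer}
For $k \in \bN$, $n = 2^k$ and $\eps > n^{-1/2}$,
\[
\frac{\lambda_k}{(\eps + n^{-1/2})^2} - 5n \le \phi_K(\eps) \le \frac{\lambda_k}{(\eps - n^{-1/2})^2} + n\,\phi_K(1).
\]
\end{proposition}

\begin{proof}
For $r > 0$, let $T_r$ be the time-one transition operator of Brownian motion killed upon leaving $rD_k$. It is self-adjoint on $L^2(rD_k)$, with norm $e^{-\lambda_k/r^2}$ and a positive principal eigenfunction $\psi$. By Anderson's inequality,
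\[
e^{-\lambda_k/r^2} \int \psi = \int \psi\, T_r 1 \le \bP\big[ W(t) \in rD_k \text{ for all } t \le 1 \big] \int \psi .
\]
Take $r = \eps - n^{-1/2}$. The event $\norm{K - W}_\infty \le n^{-1/2}$ is independent of $W$ and has probability $e^{-n\phi_K(1)}$. The upper bound on $\phi_K(\eps)$ follows.

For the lower bound, take $r = \eps + n^{-1/2}$ and consider the events
\[
A := \Big\{ \sup_{t \le 1} \norm{W(t)}_\infty \le \eps \Big\} \supseteq \{ \norm{K}_\infty \le \eps \}, \qquad A' := \big\{ \norm{W(1)}_\cH \le 2\sqrt n \big\}.
\]
Writing $W(t)$ as $tW(1)$ plus an independent bridge, Anderson's inequality shows that $\bP[A \mid W(1) = x]$ is nonincreasing along each ray from the origin. So is the indicator of $\norm{x}_\cH \le 2\sqrt n$. The length and direction of $W(1)$ are independent, and two nonincreasing functions of one real random variable are nonnegatively correlated. Hence
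\[
\bP[A \cap A'] \ge \bP[A]\,\bP[A'] \ge \tfrac34 \bP[A],
\]
the last step being Markov's inequality.

We now randomise the starting point. Let $G$ be independent of $W$ and uniform on $n^{-1/2}D_k$. In the coordinates $f(i/n)$, $0 < i < n$, the form $\norm{f}_\cH^2$ is $n$ times the second-difference matrix, and the latter has determinant $n$. Thus $n^{-1/2}D_k$ has volume $2^{n-1}\sqrt n \ge 1$, and the density $p$ of $G$ has $L^2$ norm at most one. Moreover, the increments of $G$ are bounded by $2n^{-1/2}$, which gives $\norm{G}_\cH \le 2\sqrt n$.

On $A \cap A'$, the process $G + W$ stays in $rD_k$ up to time one, and ends in the Euclidean ball $S \subset V_k$ of radius $4\sqrt n$. Comparison with a Gaussian integral shows that $S$ has volume at most $e^{8n}(2\pi)^{(n-1)/2} \le e^{9n}$. By the Cauchy-Schwarz inequality,
\[
\tfrac34 \bP[A] \le \int p\, T_r 1_S \le e^{-\lambda_k/r^2} e^{9n/2}.
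\]
Since $4/3 \le e^{n/2}$, the proof is complete.
\end{proof}

\subsection{Two-term asymptotics}

We can now state the main result.

\begin{theorem} \label{thm:main}
Let $\kappa \in (10^{-3}, 2/\pi^2)$ be the constant in \eqref{eq:kappa}, and let $X$ be any of the fields $B$, $B^\circ$, $K$ and $Z$. Then, as $\eps \downarrow 0$,
\begin{equation} \label{eq:main}
-\log \bP[\norm{X}_\infty \le \eps] = \kappa\,\eps^{-2} \left( L^3 + 3L^2\log L + O(L^2) \right), \qquad L = \log(1/\eps).
\end{equation}
\end{theorem}

\begin{proof}
For small $\eps$, choose $n = 2^k$ with $L^2/\eps^2 \le n < 2L^2/\eps^2$. Then $\log(2^{k/2}) = L + \log L + O(1)$, and \eqref{eq:rate} gives
\[
\lambda_k = \kappa \left( L^3 + 3L^2\log L + O(L^2) \right).
\]
Also, $(\eps \pm n^{-1/2})^{-2} = \eps^{-2}(1 + O(1/L))$ and $n = O(L^2/\eps^2)$. Centred balls have positive Gaussian measure, so $\phi_K(1) < \infty$. Proposition \ref{prop:kiefer} therefore proves \eqref{eq:main} for $X = K$.

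Lemma \ref{lem:grid} with $m = 1$ gives $\phi_B(x + \delta) \le \phi_Z(x) + C_1\delta^{-2}$ for $x > 0$ and $0 < \delta \le 1$. Together with \eqref{eq:order}, this shows that each of the four fields satisfies
\[
\phi_K(\eps + \delta) - C_1\delta^{-2} \le \phi_X(\eps) \le \phi_K(\eps - \delta) + C_1\delta^{-2}, \qquad 0 < \delta < \eps \le 1 .
\]
Take $\delta = \eps/L$. Replacing $\eps$ by $\eps(1 \pm 1/L)$ changes the right-hand side of \eqref{eq:main} by $O(L^2/\eps^2)$, which is also the size of $C_1\delta^{-2}$.
\end{proof}

\subsection{Fractional sheets}

The planar \textbf{fractional Brownian sheet} with Hurst index $H \in (0,1)$ is the continuous centred Gaussian field $X$ on $[0,\infty)^2$ with covariance $c_H(t,t')\,c_H(u,u')$, where $c_H(s,t) := \frac12(s^{2H} + t^{2H} - |s-t|^{2H})$. Its increments in either parameter are stationary, and $X(a\,\cdot, b\,\cdot)$ has the law of $(ab)^H X$.

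Two known results are needed. According to \cite{BL02}, $\phi_X(\eps)$ is bounded above and below by positive multiples of $\eps^{-1/H}L^{1+1/H}$ for small $\eps$. The Gaussian correlation inequality \cite{Roy14} states that $\mu(S \cap S') \ge \mu(S)\mu(S')$ for a centred Gaussian measure $\mu$ on $\bR^n$ and closed symmetric convex sets $S$ and $S'$; it extends to the events below by approximation on finite sets of parameters.

\begin{theorem} \label{thm:fractional}
For the fractional Brownian sheet $X$ with any Hurst index $H \in (0,1)$, there exists $\kappa_H \in (0,\infty)$ such that
\[
\lim_{\eps \downarrow 0} \frac{\phi_X(\eps)}{\eps^{-1/H} L^{1+1/H}} = \kappa_H .
\]
\end{theorem}

\begin{proof}
For $a > 0$, define
\begin{equation} \label{eq:Phi}
\Phi(a) := \inf_{r > 0} \Big( \frac{\phi_X(r/a^H)}{a} + r \Big) = \frac1a \inf_{x > 0} \big( \phi_X(x) + a^{1+H}x \big).
\end{equation}
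Note that $a\Phi(a)$ is nondecreasing in $a$.

\smallskip
\noindent\underline{Step 1}: \emph{For $a, b \in \bN$, we have $\Phi(ab) \le \Phi(a) + \Phi(b) + 10$.} For integers $0 \le i < a$ and $0 \le j < b$, and for $(t,u) \in [i,i+1] \times [j,j+1]$, write
\[
X(t,u) = \big( X(t,u) - X(i,u) \big) + \big( X(i,u) - X(i,j) \big) + X(i,j).
\]
We see that $|X| \le r + s + 1$ on $[0,a] \times [0,b]$ when all of the following events occur:
\begin{itemize}
\item for each $i$, $|X(t,u) - X(i,u)| \le r$ on $[i,i+1] \times [0,b]$, an event of probability $e^{-\phi_X(r/b^H)}$;
\item for each $j$, $|X(t,u) - X(t,j)| \le s$ on $[0,a] \times [j,j+1]$, an event of probability $e^{-\phi_X(s/a^H)}$;
\item $|X| \le 1$ at all integer points of $[0,a] \times [0,b]$.
\end{itemize}
Let $N = ab$, and let $\xi \in \bR^N$ collect the increments of $X$ over the unit squares. Its covariance matrix $\Sigma$ has unit diagonal. The last event reads $\xi \in S$, where $S \subseteq [-4,4]^N$ is symmetric and convex; it has volume $2^N$, since forming double partial sums is a linear map of determinant one. Add an independent standard normal vector to $\xi$. Anderson's inequality and the bound $\det(\Sigma + \mathrm{id}) \le 2^N$ give
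\[
\bP[\xi \in S] \ge 2^N (4\pi)^{-N/2} e^{-8N} \ge e^{-9N}.
\]
By the Gaussian correlation inequality,
\[
\phi_X\Big( \frac{r+s+1}{(ab)^H} \Big) \le a\,\phi_X\Big( \frac{r}{b^H} \Big) + b\,\phi_X\Big( \frac{s}{a^H} \Big) + 9ab .
\]
Divide by $ab$, add $r + s + 1$, and minimise over $r$ and $s$.

\smallskip
\noindent\underline{Step 2}: \emph{As $a \to \infty$ through the reals, $\Phi(a)/\log a$ converges to}
\[
\omega := \inf \big\{ (\Phi(b) + 10)/\log b \ \big| \ b \in \bN,\ b \ge 2 \big\}.
\]
The lower limit is at least $\omega$, because $a\Phi(a) \ge \lfloor a \rfloor \Phi(\lfloor a \rfloor)$. For the upper limit, fix integers $b \ge 2$ and $M \ge 1$. Given large $a$, choose $p \in \bN$ with $M \le a/b^p < bM$, and let $m := \lceil a/b^p \rceil$. Then $m \le bM$ and $a \le mb^p \le (1 + 1/M)a$. By monotonicity and Step 1,
\[
\Phi(a) \le (1 + 1/M)\,\Phi(mb^p) \le (1 + 1/M) \big( \Phi(m) + p(\Phi(b) + 10) \big).
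\]
Divide by $\log a \ge p\log b$, let $a \to \infty$ and then $M \to \infty$, and take the infimum over $b$.

\smallskip
\noindent\underline{Step 3}: Put $N_\eps := \eps^{-1/H}L^{1+1/H}$, and
\[
g_\eps(y) := \frac{1}{N_\eps} \inf_{x > 0} \Big( \phi_X(x) + \frac{yN_\eps}{\eps}\, x \Big), \qquad y \ge 0 .
\]
Each $g_\eps$ is concave and nondecreasing, with $g_\eps(0) = 0$. Gaussian measures are log-concave, so $\phi_X$ is convex; it is also nonincreasing. Existence of a supporting line at $\eps$ gives
\[
\phi_X(\eps)/N_\eps = \sup_{y \ge 0} \big( g_\eps(y) - y \big).
\]
For $y > 0$, apply \eqref{eq:Phi} and Step 2 with $a = y^{1/(1+H)}(L/\eps)^{1/H}$. We find
\[
g_\eps(y) = \frac{a\Phi(a)}{N_\eps} \longrightarrow g(y) := \frac{\omega}{H}\, y^{1/(1+H)}, \qquad \eps \downarrow 0 .
\]
By monotonicity, the convergence is uniform on compact subsets of $[0,\infty)$. Choose $y_1 > 0$ with $g(y_1) < y_1$. For small $\eps$, concavity gives $g_\eps(y) < y$ for all $y \ge y_1$, so the supremum above may be restricted to $[0,y_1]$. Hence $\phi_X(\eps)/N_\eps$ converges to the finite number $\kappa_H := \sup_{y \ge 0}(g(y) - y)$. This number is positive by \cite{BL02}.
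\end{proof}

\section{Applications to Weighted Norms and Laws of the Iterated Logarithm} \label{sec:app}

\subsection{Weighted uniform norms}

The constant $\kappa$ is a cost per unit area, in the following sense.

\begin{theorem} \label{thm:weight}
For every bounded Riemann integrable $w : [0,1]^2 \to [0,\infty)$,
\[
\lim_{\eps \downarrow 0} \frac{\eps^2}{L^3} \log \bP[\norm{wB}_\infty \le \eps] = -\kappa \int_{[0,1]^2} w^2 .
\]
\end{theorem}

\begin{proof}
Assume that $w$ is not identically zero, and fix $m \in \bN$ and $\delta \in (0,1)$. For each square $R$ in Lemma \ref{lem:grid}, let $\underline w_R$ and $\overline w_R$ be the infimum and supremum of $w$ on $R$. For small $\eps$, and with the convention $\phi_Z(\infty) = 0$,
\[
\sum_R \phi_Z\Big( \frac{m\eps}{\underline w_R} \Big) \le -\log\bP[\norm{wB}_\infty \le \eps] \le \sum_R \phi_Z\Big( \frac{m(1-\delta)\eps}{\overline w_R} \Big) + \frac{C_m\norm{w}_\infty^2}{\delta^2\eps^2}.
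\]
The left inequality comes from discarding $Y_m$ by Anderson's inequality. The right one comes from requiring $\norm{wZ_m}_\infty \le (1-\delta)\eps$ and $\norm{wY_m}_\infty \le \delta\eps$.

Multiply by $\eps^2/L^3$. By Theorem \ref{thm:main}, the outer expressions converge to $\kappa$ times the lower Darboux sum of $w^2$, and to $\kappa(1-\delta)^{-2}$ times its upper Darboux sum. It remains to let $m \to \infty$ and $\delta \downarrow 0$.
\end{proof}

In particular, the small ball constant of the sheet restricted to a Jordan measurable subset of the square equals $\kappa$ times the area of that set.

\subsection{Chung's law}

We now let $B$ be indexed by $[0,\infty)^2$ and $K$ by $[0,\infty) \times [0,1]$. For large $T$, set
\[
\eta(T) := \frac{(\log\log\log T)^{3/2}}{(\log\log T)^{1/2}} .
\]

\begin{theorem} \label{thm:chung}
Let $M(T) := \sup_{R_T}|X|$, where either $X = B$ and $R_T = [0,\sqrt T]^2$, or $X = K$ and $R_T = [0,T] \times [0,1]$. Then, almost surely,
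\[
\liminf_{T \to \infty} \frac{M(T)}{\sqrt T\,\eta(T)} = \sqrt{\frac{\kappa}{8}} .
\]
\end{theorem}

\begin{proof}
Given Theorem \ref{thm:main}, this is the usual Borel-Cantelli argument. Let $c_* := \sqrt{\kappa/8}$. The variable $M(T)$ has the law of $\sqrt T M(1)$, and $\log(1/\eta(T)) \sim \frac12\log\log\log T$. Hence, for $c > 0$,
\begin{equation} \label{eq:lil}
\bP\big[ M(T) \le c\sqrt T\,\eta(T) \big] = (\log T)^{-(c_*/c)^2 + o(1)} .
\end{equation}

If $c < c_*$, these probabilities are summable along $T_j = q^j$, for any $q > 1$. Since $M$ is nondecreasing and $\eta$ is eventually decreasing, the lower limit is at least $c/\sqrt q$ almost surely. Let $q \downarrow 1$ and $c \uparrow c_*$.

If $c > c_*$, choose $1 < p < (c/c_*)^2$ and $T_j := \exp(j^p)$. Let $z_j$ be the upper right corner of $R_{T_j}$, and define $X_j(z) := X(z) - X(z \wedge z_{j-1})$ for $z \in R_{T_j}$, the minimum being coordinatewise. The field $X_j$ depends only on the white noise in $R_{T_j} \setminus R_{T_{j-1}}$, and the subtracted field only on that in $R_{T_{j-1}}$. Thus the events
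\[
\Big\{ \sup_{R_{T_j}}|X_j| \le c\sqrt{T_j}\,\eta(T_j) \Big\}
\]
are independent, and by Anderson's inequality their probabilities are at least those in \eqref{eq:lil} at $T = T_j$. These have a divergent sum, so infinitely many of the events occur almost surely.

Since $\bE[M(1)] < \infty$, almost surely $M(T_{j-1}) \le j^2\sqrt{T_{j-1}}$ for all large $j$, and this bound is $o(\sqrt{T_j}\,\eta(T_j))$. As $M(T_j) \le \sup_{R_{T_j}}|X_j| + M(T_{j-1})$, the lower limit is at most $c$. Let $c \downarrow c_*$.
\end{proof}

\subsection{An example: the sequential Kolmogorov-Smirnov statistic}

Let $F_m$ be the empirical distribution function of the first $m$ terms of an independent sequence with common continuous distribution function $F$. Then, almost surely,
\begin{equation} \label{eq:ks}
\liminf_{n \to \infty} \frac{1}{\sqrt n\,\eta(n)} \max_{m \le n}\, \sup_{x \in \bR}\, m\,|F_m(x) - F(x)| = \sqrt{\frac{\kappa}{8}} .
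\end{equation}
To see this, reduce to the uniform distribution on $[0,1]$ by applying $F$. By \cite[Theorem 4]{KMT75}, the sequence can be constructed together with a Kiefer process $K$ so that, almost surely,
\[
\sup_{u \in [0,1]} \big| m(F_m(u) - u) - K(m,u) \big| = O(\log^2 m).
\]
The suprema of $|K(t,u) - K(m,u)|$ over $[m,m+1] \times [0,1]$ are identically distributed with Gaussian tails, so they are almost surely $O(\log m)$. Both errors are negligible compared with $\sqrt n\,\eta(n)$, and \eqref{eq:ks} follows from Theorem \ref{thm:chung}.

\appendix

\section{Ground State Energy} \label{sec:energy}

Two classical facts on the functional $\cE$ are given here in the form used in Section \ref{sec:eigen}. Throughout, $V$ is a finite-dimensional Euclidean space, and all potentials on $V$ are continuous and tend to infinity at infinity.

\subsection{Localisation}

The first is a continuous version of the IMS localisation formula; see \cite[Section 3.1]{CFKS87}.

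\begin{lemma} \label{lem:localise}
Let $(y,x) \mapsto \chi_y(x)$ be locally Lipschitz on $\bR^p \times V$, and suppose that, for almost every $x \in V$,
\[
\int_{\bR^p} \chi_y(x)^2 \ud y = 1, \qquad \frac12 \int_{\bR^p} |\nabla\chi_y(x)|^2 \ud y \le C .
\]
Let $U$ and $U_y$, $y \in \bR^p$, be potentials such that $(y,x) \mapsto U_y(x)$ is measurable and bounded below, and $U \ge \int \chi_y^2 U_y \ud y$. If $e \in \bR$ satisfies $Q_{U_y}(\chi_y\psi) \ge e\int \chi_y^2\psi^2$ for all $y$ and all test functions $\psi$, then $\cE(U) \ge e - C$. In particular, one may take $U_y = U$ for all $y$.
\end{lemma}

\begin{proof}
By the Cauchy-Schwarz inequality, $\int |\chi_y\nabla\chi_y| \ud y$ is essentially bounded on $V$. By Fubini's theorem, $\int \chi_y\nabla\chi_y \ud y$ is the distributional gradient of the constant $1/2$, so it vanishes almost everywhere. Expanding the square then gives
\[
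\frac12 \int_{\bR^p} |\nabla(\chi_y\psi)|^2 \ud y \le \frac12 |\nabla\psi|^2 + C\psi^2 .
\]
For a normalised test function $\psi$, it follows that $Q_U(\psi) + C \ge \int Q_{U_y}(\chi_y\psi) \ud y \ge e$.
\end{proof}

\subsection{Convexity}

The second is due to Brascamp and Lieb \cite{BL76}.

\begin{lemma} \label{lem:convex}
If $U_y$, $y \in \bR^p$, are potentials such that $(y,x) \mapsto U_y(x)$ is convex, then $y \mapsto \cE(U_y)$ is convex.
\end{lemma}

\begin{proof}
Let $S$ be the unit ball of $V$, and $W$ a standard Brownian motion in $V$. By the Feynman-Kac formula,
\[
J_t(y) := \int_S \bE\Big[ e^{-\int_0^t U_y(x + W(s)) \ud s}\, 1_S(x + W(t)) \Big] \ud x = \Big\langle 1_S,\, e^{t(\frac12\Delta - U_y)} 1_S \Big\rangle_{L^2}.
\]
The operator $-\frac12\Delta + U_y$ has discrete spectrum and a strictly positive ground state. Hence $\cE(U_y) = -\lim_{t \to \infty} t^{-1}\log J_t(y)$.

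If the time integral is replaced by a Riemann sum, $J_t$ becomes a marginal of a log-concave function, and is log-concave in $y$ by Pr\'ekopa's theorem \cite{Pre73}. Dominated convergence shows that $J_t$ itself is log-concave, and the claim follows upon letting $t \to \infty$.
\end{proof}

\end{document}
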